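\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathcal G}
\newcommand{\pa}{\partial}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\fc}{\mathfrak c}
\newcommand{\curl}{\operatorname{curl}}

\begin{document}

\title{Positive Lyapunov exponents for the 2D Euler equations near Couette flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-shear solution of the Euler equations on $\T\times\R$ which starts Gevrey-close to the Couette flow has a positive Lyapunov exponent. More precisely, the linearized flow along it grows exponentially as a map from any Sobolev space to $L^2$, and generic Jacobi fields grow exponentially. For every $\gamma>0$, some smooth errors of size $\delta$ reach size $\delta^\gamma$ in time $O(\log\delta^{-1})$. This gives the exponential instability predicted by Arnold on an open set of Gevrey initial data. It occurs although the solution converges to a stable shear flow and fluid particles separate at most linearly. The same instability holds for any solution, of any size, which scatters in the Gevrey-2 class to a monotone shear flow with an $x$-dependent profile.
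\end{abstract}
\maketitle

\section{Introduction}

\subsection{Predictability problems}
How long the motion of a fluid can be predicted is a basic question of hydrodynamics. In 1966 Arnold \cite{Ar} described ideal flows as geodesics on the group of volume preserving diffeomorphisms and found that the curvature of this group is negative in many directions. He was led to expect that nearby flows typically separate exponentially fast, so that an initial error $\delta$ spoils a forecast after a time of order $\log\delta^{-1}$. See \cite[Chapter IV]{AK}.

We study this question for the Euler equations in $\Omega=\T\times\R$, $\T=\R/2\pi\mathbb Z$:
\begin{equation}\label{euler}
\pa_tu+u\cdot\nabla u+\nabla q=0,\qquad \nabla\cdot u=0 .
\end{equation}
We write $u=(u^{(1)},u^{(2)})$ for the velocity, $\omega=\curl u=\pa_xu^{(2)}-\pa_yu^{(1)}$ for the vorticity and $X_t$ for the flow map. An infinitesimal error $w$ in the velocity solves
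\begin{equation}\label{lin}
\pa_tw+u\cdot\nabla w+w\cdot\nabla u+\nabla q'=0,\qquad\nabla\cdot w=0 .
\end{equation}
The resulting error in the particle positions is the Jacobi field $J$, given by
\begin{equation}\label{jac}
\pa_tJ+u\cdot\nabla J-J\cdot\nabla u=w
\end{equation}
with $J(0)=0$. Let $S(t):w(0)\mapsto w(t)$ be the solution operator of \eqref{lin}, and let $H^N_\sigma$ be the space of divergence free fields in $H^N$. Set
\[
\Gamma_N(T)=\sup_{0\le t\le T}\|S(t)\|_{H^N_\sigma\to L^2},\qquad L=\sup_{t\ge0}\|\nabla u(t)\|_{L^\infty}.
\]
The energy estimate gives $\Gamma_N(T)\le e^{LT}$. The exponential growth rate of $\Gamma_0$ is the top Lyapunov exponent of $u$ in the energy norm. A lower bound for $\Gamma_N$ is stronger when $N$ is larger.

Curvature alone does not give such a lower bound, as Preston \cite{Pr} showed. For the Couette flow $u=(y,0)$, the vorticity of $w$ is simply transported, so $\Gamma_1$ is bounded. Exponential growth is known for steady flows with an unstable eigenvalue or a hyperbolic stagnation point, but these are special solutions. Arnold's expectation concerns typical ones, and it raises the following problem:

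\smallskip
{\it Is there an open set of smooth initial data for the two-dimensional Euler equations, with no symmetry imposed, on which the Lyapunov exponent is positive and Jacobi fields grow exponentially?}
\smallskip

To our knowledge no such set was known. The closest growth results are listed in the table.

\begin{center}\small
\begin{tabular}{|l|l|l|}
\hline
Background flow & Source of growth & Reference\\ \hline
Steady & Unstable eigenvalue & \cite{LZ}\\ \hline
Steady & Hyperbolic stagnation point & \cite{FV}\\ \hline
Chosen solution near Couette, finite time & Echo chain & \cite{DM}\\ \hline
Single wave $c\cos(x-ty)$, model equation & Echo chain & \cite{DZ1}\\ \hline
\end{tabular}
\end{center}

\subsection{Positive Lyapunov exponents near the Couette flow}
Fix $s_0\in(\frac12,1)$ and $r_0>0$, and let
$\|f\|_{(r)}^2=\sum_k\int|\hat f(k,\eta)|^2e^{2r(|k|+|\eta|)^{s_0}}d\eta$. We consider the open ball
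\[
\mathcal B_\epsilon=\Big\{f_{in}:\ \int_\Omega f_{in}=0,\ \int_\Omega|yf_{in}|<\epsilon,\ \|f_{in}\|_{(r_0)}<\epsilon\Big\}
\]
and the data $u(0)=(y,0)+\nabla^\perp\Delta^{-1}f_{in}$. Their long time behavior is described by the theorem of Bedrossian and Masmoudi. Here $P_0$ is the average in $x$, and $f_{\neq}=f-P_0f$.

\begin{theorem}[{\cite[Theorem 1]{BM}}]\label{thm-BM}
Let $\epsilon$ be small, $f_{in}\in\mathcal B_\epsilon$, and
$f(t,x,y)=1+\omega\big(t,x+\int_0^tP_0u^{(1)}(s,y)ds,y\big)$. There are $f_\infty(x,y)$ and $b(y)$ such that $\|f_\infty\|_{(r_0/2)}\lesssim\epsilon$ and
\[
\|f(t)-f_\infty\|_{(r_0/2)}\lesssim\frac{\epsilon^2}{\jt},\qquad
\|P_0u^{(1)}(t)-b\|_{(r_0/2)}\lesssim\frac{\epsilon^2}{\jt^2},\qquad
\|u_{\neq}(t)\|_{L^2}\lesssim\frac{\epsilon}{\jt}.
\]
\end{theorem}

Our main result says that all these solutions, except the shear flows, are exponentially unstable.

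\begin{theorem}\label{thm-main}
There is $\epsilon>0$ such that the following holds for every $f_{in}\in\mathcal B_\epsilon$. The flow map satisfies $\|DX_t\|_{L^\infty}\lesssim\jt$. If $f_{in}$ is independent of $x$, then $\Gamma_1$ is bounded. In all other cases there is $\lambda=\lambda(u)>0$ with the following properties.
\begin{enumerate}
\item For every $N\ge0$, we have $\Gamma_N(T)\ge e^{\lambda T}$ for all large $T$.
\item For $w(0)$ in a residual subset of $H^\infty_\sigma$, the solutions of \eqref{lin} and \eqref{jac} satisfy
\[
\limsup_{t\to\infty}\frac{\log\|w(t)\|_{L^2}}t\ge\lambda,\qquad
\limsup_{t\to\infty}\frac{\log\|J(t)\|_{L^2}}t\ge\lambda .
\]
\item Let $N\ge0$ and $0<\gamma<1$. For every small $\delta>0$ there is a smooth solution $\tilde u$ of \eqref{euler} with
\[
\|\tilde u(0)-u(0)\|_{H^N}\le\delta,\qquad
\sup_{0\le t\le\frac2\lambda\log\delta^{-1}}\|\tilde u(t)-u(t)\|_{L^2}\ge\delta^\gamma .
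\]
\end{enumerate}
\end{theorem}

\begin{remark}
The non-shear data are open and dense in $\mathcal B_\epsilon$, so the problem above has a positive answer. The time in (3) is optimal up to a constant factor, since $\|\tilde u(t)-u(t)\|_{L^2}\le e^{Lt}\delta$. Neither classical mechanism is present: the stretching of the fluid is at most linear, and the limit $(b,0)$ is linearly stable by Lemma \ref{lem-shear}.
\end{remark}

\begin{remark}
The set of background flows is open in the Gevrey topology, while the errors are measured in Sobolev norms. We do not obtain an open set in a Sobolev topology, and we do not compute the exponent. In (3) we do not claim that the error reaches order one.
\end{remark}

\subsection{Instability of scattering solutions}
The instability needs no smallness. A family of functions is called \emph{bounded in $\G$} (the Gevrey-2 class) if $\|\pa^\mu f\|_{L^\infty}\le CR^{|\mu|}(\mu!)^2$ for all multi-indices $\mu$, with the same $C,R$ for all its members.

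\begin{definition}
Let $b'\in\G$ and $\inf b'>0$. A smooth solution $u$ of \eqref{euler} with $P_0u^{(2)}=0$ \emph{scatters to $b$} if $u-(b,0)$ is bounded, $P_0u^{(1)}(t,y)\to b(y)$ for each $y$ as $t\to\infty$, and the profile
\[
F(t,z,v)=\omega\big(t,z+tv,b^{-1}(v)\big),\qquad t\ge0,
\]
is bounded in $\G$.
\end{definition}

Such a profile has a limit $F_\infty$, see Lemma \ref{lem-base}.

\begin{theorem}\label{thm-scat}
Suppose that $u$ scatters to $b$ and $\pa_zF_\infty\not\equiv0$. Then conclusions (1)--(3) of Theorem \ref{thm-main} hold for some $\lambda>0$.
\end{theorem}

\subsection{New ideas and potential applications}
At time $t$ the vorticity consists of filaments of width $t^{-1}$, whose amplitude does not decay. Magnified by the factor $t$, the flow is a Couette flow with a periodic ripple. The first new ingredient is that \emph{every} nonconstant ripple is unstable to long waves. This replaces the mode by mode analysis of echo chains, and it rules out cancellations for an arbitrary profile.

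The local picture has polynomially small errors, which could grow faster than the mode we follow. The second ingredient is a localization in space and frequency with exponentially small errors, valid for times in $[T,(1+\beta)T]$. The third is a duality argument which transfers the growth back to time zero. It needs no sharp upper bound on $[0,T]$.

The growth mechanism is local. We therefore expect it to apply also to the damping solutions in a channel constructed in \cite{IJ,MZ}, but we do not treat boundaries here.

\subsection{Historical comments}
Small-scale defects that destabilize the Couette flow were studied by Gill \cite{Gi}. Sinusoidal ripples were studied by Li and Lin \cite{LL}; see also \cite{DZ2}. Haynes \cite{Ha} found that long sheared waves on a $\beta$-plane eventually become barotropically unstable. Echoes in shear flows were analyzed by Vanneste, Morrison and Warn \cite{VMW}.

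Deng and Masmoudi \cite{DM} used echo chains to show that Theorem \ref{thm-BM} fails below Gevrey-2 regularity. Their background is specially chosen, and its size is tied to the frequency $\eta$ of the perturbation. Thus a fixed background is followed only for a finite time. Deng and Zillinger \cite{DZ1} obtained growth $e^{c\sqrt\eta}$ for all large $\eta$ in a linear model around a single wave, with the transport by the wave omitted. This is the closest precedent, because growth of this order on times $t\approx\sqrt\eta$ is exponential in $t$.

Deng and Masmoudi also asked whether the mechanism is generic \cite[Section 1.3.2]{DM}. Proposition \ref{prop-window} answers a linearized form of that question: growth $e^{c\sqrt\eta}$ occurs in the full linearized equation around every non-shear background in $\mathcal B_\epsilon$. The growth of derivatives of a single solution is a different problem, for which we refer to \cite{KS,AS}.

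\medskip
\noindent{\bf Notations}: We write $a^\perp=(-a^{(2)},a^{(1)})$, $\jt=(1+t^2)^{1/2}$, and $(\cdot,\cdot)$ for the $L^2$ product. The Leray projection is $\mathbb P$. A field in $L^2_\sigma(\Omega)$ is determined by its curl. The Fourier variables of $(z,v)$ are $(k,\eta)$, and Fourier transforms are unitary. Constants may depend on $u$. A factor $e^{o(T)}$ may also depend on the Sobolev indices and on the fixed parameters.

We use without comment that bounded sets of $\G$ are stable under derivatives, products, composition, and inversion of maps with derivative bounded below. If their supports lie in a fixed compact set, their Fourier transforms are bounded by $Ce^{-c|\zeta|^{1/2}}$. We also use the classical global well-posedness of \eqref{lin}, and of \eqref{euler} for perturbations in $H^\infty_\sigma$, with smooth dependence on parameters. The unbounded coefficient $b(y)$ multiplies only $\pa_x$, so a cutoff in $y$ justifies the energy identities below.

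\section{Main ideas and sketch of the proof}
In Sections 2--4 the solution $u$ scatters to $b$.

\subsection{The profile variables}
Let $v=b(y)$, $z=x-tv$ and $p=b'\circ b^{-1}$. Then $\pa_x=\pa_z$, $\pa_y=p(\pa_v-t\pa_z)$, and $\pa_t+b\pa_x$ becomes $\pa_t$. Let $\Psi(t,z,v)$ be the stream function of $u-(b,0)$. With $\{f,g\}=\pa_zf\pa_vg-\pa_vf\pa_zg$, we have
\begin{equation}\label{prof}
u-(b,0)=\big(-p(\pa_v-t\pa_z)\Psi,\ \pa_z\Psi\big),\qquad \pa_tF+p\{\Psi,F\}=0 .
\end{equation}
The following properties are proved in Appendix \ref{app-A}.

\begin{lemma}\label{lem-base}
(a) The families $\jt^2\nabla\Psi$, $t\ge0$, and $t^3\big(\Psi_{\neq}-t^{-2}p^{-2}\pa_z^{-2}F_{\neq}\big)$, $t\ge1$, are bounded in $\G$.

(b) There is $F_\infty\in\G$ such that $\jt(F-F_\infty)$ is bounded in $\G$. For each $n$,
\begin{equation}\label{dtF}
\|\pa_tF\|_{C^n}\le C_n\jt^{-2}\|F_{\neq}\|_{C^{n+5}} .
\end{equation}

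(c) We have $\|DX_t\|_{L^\infty}+\|DX_t^{-1}\|_{L^\infty}\lesssim\jt$, and for $j\ge1$,
\begin{equation}\label{gradu}
|\pa_xu^{(1)}|=|\pa_yu^{(2)}|\lesssim\jt^{-1},\qquad|\pa_xu^{(2)}|\lesssim\jt^{-2},\qquad|\nabla^ju|\le C_j\jt^{j-1}.
\end{equation}
\end{lemma}

Let $g$ be the vorticity and $t^{-2}\varphi$ the stream function of $w$, written in the variables $(z,v)$. Define
\[
D_v=t^{-2}\pa_v,\qquad D_z=t^{-2}\pa_z,\qquad B=t^{-1}(\pa_v-t\pa_z).
\]
Since $t^{-1}\pa_z=D_v-t^{-1}B$, the curl of \eqref{lin} is the system
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\pa_tg=(a_1D_v+a_2D_z)g+(a_3D_v+a_4D_z)\varphi,\\
&g=\mathcal E\varphi,\qquad \mathcal E=(D_v-t^{-1}B)^2+a_5B^2+t^{-1}a_6B .
\end{aligned}\right.
\end{equation}
Its coefficients
\[
(a_1,\dots,a_6)=\big(-pt^2\pa_z\Psi,\ pt^2\pa_v\Psi,\ p\pa_zF,\ -p\pa_vF,\ p^2,\ pp'\big)
\]
are bounded in $\G$.

\subsection{The frozen system}
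From now until the end of Section 4 we assume $\pa_zF_\infty\not\equiv0$. Fix $v_0$ such that $F_\infty(\cdot,v_0)$ is not constant, and set
\[
p_0=p(v_0),\qquad V(z)=p_0^{-1}\pa_z^{-1}(F_\infty)_{\neq}(z,v_0).
\]
The function $V$ is real, periodic and nonconstant. Let $(a_1^0,\dots,a_6^0)=(-V,0,p_0^2V'',0,p_0^2,0)$. By Lemma \ref{lem-base},
\begin{equation}\label{freeze}
|a_j-a_j^0|\lesssim|v-v_0|+t^{-1},\qquad j=1,3,5 .
\end{equation}

Consider a packet near $v=v_0$ with $\eta\approx\kappa t^2$ and $|k|\ll t^2$, where $\kappa=\alpha p_0$ and $\alpha>0$ will be chosen. On such a packet $D_v\approx i\kappa$ and $D_z\approx0$. If we make these replacements, put $a_j^0$ for $a_j$ and drop $t^{-1}B$, then \eqref{sys} decouples in $\eta$. It becomes $\pa_t\hat g=\kappa A(-\eta/t)\hat g$, where
\begin{equation}\label{A}
A(s)=-i\Big[V+V''\big(\alpha^2+(s-i\pa_z)^2\big)^{-1}\Big]\quad\text{on }L^2(\T).
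\end{equation}
The variable $s=-\eta/t$ increases at speed $\eta/t^2\approx\kappa$. We are thus led to the equation $dg/ds=A(s)g$. It is periodic in $s$ up to a shift of $k$, and it has an unstable Floquet multiplier when $\alpha$ is small.

\subsection{From the frozen system to the Lyapunov exponent}
In Section 3 we turn this formal reduction into a growing solution of \eqref{lin} on $[T,(1+\beta)T]$. That solution might be very large at time zero. In Section 4 we show that backward growth is itself bounded by $\Gamma_N$. Hence the gain on the interval is essentially at most $\Gamma_N^2$, and Theorem \ref{thm-scat} follows. In Section 5 we prove that in $\mathcal B_\epsilon$ only the shear flows have $\pa_zF_\infty\equiv0$.

\section{Lower bound estimate on a late time interval}
The purpose of this section is the following proposition.

\begin{proposition}\label{prop-window}
There are $\beta\in(0,1)$ and $\lambda_1>0$ such that for every large $T$, equation \eqref{lin} has a solution $w\in C([0,\infty);H^\infty_\sigma)$ with
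\[
\|w(T)\|_{H^n}\le e^{o(T)}\ \text{ for each }n,\qquad\|w((1+\beta)T)\|_{L^2}\ge e^{\lambda_1T}.
\]
\end{proposition}

\subsection{Instability of the frozen system}
The next lemma is proved in Appendix \ref{app-B}.

\begin{lemma}\label{lem-ray}
Let $V\in C^\infty(\T)$ be real and nonconstant. For every small $\alpha>0$ there are $\fc$ with $\operatorname{Im}\fc>0$ and a smooth, exponentially decaying $\phi\not\equiv0$ on $\R$ such that
\begin{equation}\label{ray}
(V-z-\fc)(\phi''-\alpha^2\phi)=V''\phi .
\end{equation}
\end{lemma}

We fix one such $\alpha$, and with it $\kappa=\alpha p_0$. We express the instability by an indefinite quadratic form, as in the theory of exponential dichotomies \cite{Co}.

\begin{lemma}\label{lem-Q}
There are $\sigma>0$, a trigonometric polynomial $f_*$, and self-adjoint operators $Q(s)$ on $L^2(\T)$, of class $C^1$ in $s\in\R$ with $Q$ and $Q'$ uniformly bounded, such that
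\begin{gather}
Q'+QA+A^*Q\ge2\sigma Q+\tfrac12,\label{Q1}\\
\big(Q(-n)e^{inz}f_*,e^{inz}f_*\big)=\big(Q(0)f_*,f_*\big)>0\qquad(n\in\mathbb Z).\label{Q2}
\end{gather}
\end{lemma}

\begin{proof}
The operators $A(s)$ are uniformly bounded and norm continuous, and $A(s+1)=e^{-iz}A(s)e^{iz}$. Let $\mathcal U(r,s)$ be their propagator and $\mathcal M=e^{iz}\mathcal U(1,0)$. Then
\begin{equation}\label{floq}
\mathcal U(r+1,s+1)=e^{-iz}\mathcal U(r,s)e^{iz},\qquad\mathcal U(n,0)=e^{-inz}\mathcal M^n .
\end{equation}
By Duhamel's formula, $\mathcal M$ differs from the unitary operator $e^{i(z-V)}$ by a compact operator. Its spectrum outside the closed unit disc is therefore discrete.

Let $G=\phi''-\alpha^2\phi$, with $\phi$ from Lemma \ref{lem-ray}. It is nonzero, it decays exponentially, and $(z+\fc)G=VG-V''\phi$. Let $g(s,\cdot)$ be the $2\pi$-periodization of $e^{-is(z+\fc)}G(z)$. The periodization of $e^{-is(z+\fc)}\phi$ is $-(\alpha^2+(s-i\pa_z)^2)^{-1}g$. Hence $\pa_sg=A(s)g$. The Fourier coefficients of $g(s)$ are nonzero multiples of $\hat G(k+s)$, so $g\not\equiv0$ and thus $g(0)\ne0$. Also $g(1)=e^{-i\fc}e^{-iz}g(0)$. Therefore $\mathcal Mg(0)=e^{-i\fc}g(0)$, with $|e^{-i\fc}|>1$.

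Choose $0<\sigma<\operatorname{Im}\fc$ such that $\mathcal M$ has no spectrum on the circle of radius $e^\sigma$. Let $E_+$ and $E_-$ be the Riesz projections for its exterior and interior. Put $E_\pm(s)=\mathcal U(s,0)E_\pm\mathcal U(0,s)$ and $\mathcal U_\pm(r,s)=e^{-\sigma(r-s)}\mathcal U(r,s)E_\pm(s)$. By \eqref{floq}, $\|\mathcal U_\pm(r,s)\|\le Ce^{-c|r-s|}$ when $\pm(s-r)\ge0$. Define
\[
(Q(s)f,f)=\int_{-\infty}^s\|\mathcal U_+(r,s)f\|^2dr-\int_s^\infty\|\mathcal U_-(r,s)f\|^2dr .
\]
Differentiating along solutions gives
\[
Q'+QA+A^*Q=2\sigma Q+E_+(s)^*E_+(s)+E_-(s)^*E_-(s).
\]
This proves \eqref{Q1} and the bound on $Q'$. The equality in \eqref{Q2} follows from \eqref{floq}. Finally $E_-g(0)=0$, so $(Q(0)g(0),g(0))>0$. We take $f_*$ close to $g(0)$.
\end{proof}

\subsection{Upper bound estimates for a truncated system}
We choose small parameters $\rho,\theta,\beta$ in this order, with $\beta\le\rho$, and then take $T$ large. Throughout,
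\[
t\in[T,(1+\beta)T],\qquad k_0=\lfloor\kappa T\rfloor,\qquad\eta_0=k_0T .
\]
Fix $\chi\in\G(\R)$ with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and support in $[-2,2]$. Let $\chi_j(v)=\chi(2^j(v-v_0)/\rho)$ for $j=0,1,2$. We replace the coefficients in \eqref{sys} by $\tilde a_j=a_j^0+\chi_0(a_j-a_j^0)$. We replace $D_v,D_z$ by the multipliers
\[
\tilde D_v=\frac i{t^2}\Big[\eta_0+(\eta-\eta_0)\chi\Big(\frac{\eta-\eta_0}{\rho T^2}\Big)\Big],\qquad
\tilde D_z=\frac{ik}{t^2}\chi\Big(\frac k{\rho T^2}\Big),
\]
and leave $B$ unchanged. This gives the truncated system
\begin{equation}\label{trunc}
\pa_tg=(\tilde a_1\tilde D_v+\tilde a_2\tilde D_z)g+(\tilde a_3\tilde D_v+\tilde a_4\tilde D_z)\varphi,\qquad g=\tilde{\mathcal E}\varphi .
\end{equation}

We localize its solutions with exponential weights; weights in $v$ serve a similar purpose in \cite{DM}. The function
\[
\ell(\zeta)=\theta\min\big(|\zeta|/T,\ |\zeta|^{1/2}\big)
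\]
is concave and increasing in $|\zeta|$, hence subadditive. Define
\[
\|g\|_{\mathcal X_1}=\|e^{\ell(k,\eta-\eta_0)}\hat g\|_{L^2},\qquad
\|g\|_{\mathcal X_2}=\|e^{\ell(T^2(v-v_0))}g\|_{L^2},\qquad K=(\kappa^2-p_0^2B^2)^{-1}.
\]

\begin{lemma}\label{lem-op}
There is $M\ge1$ such that for every small $\rho$ one can find $\theta\in(0,1)$ with the following property for $\beta\le\rho$ and large $T$. On each of $L^2,\mathcal X_1,\mathcal X_2$ the operator $\tilde{\mathcal E}K$ is invertible. With $\varphi=K(\tilde{\mathcal E}K)^{-1}g$, system \eqref{trunc} takes the form $\pa_tg=\mathcal L(t)g$, and in each of the three norms
\begin{equation}\label{Mb}
\|\varphi\|+\|\mathcal L(t)g\|\le M\|g\| .
\end{equation}
Moreover,
\begin{equation}\label{close}
\|\mathcal L(t)-\kappa A(-\eta/t)\|_{L^2\to L^2}\le M\rho .
\end{equation}
\end{lemma}

\begin{proof}
For fixed $\rho$, each function $a=\chi_0(a_j-a_j^0)$ satisfies $|\hat a(\zeta)|\le C_\rho e^{-2c_\rho|\zeta|^{1/2}}$, uniformly in $t$. We choose the constants so that the same bound holds for the Fourier coefficients of $V,V''$ and for the Fourier transform of $m(r)=r\chi(r/\rho)$. Take $\theta<\min(c_\rho,\alpha/2,1)$.

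Conjugation by the weight of $\mathcal X_1$ changes multiplication by $a$ by an operator whose Fourier kernel is bounded by $(e^{\ell(\zeta-\zeta')}-1)|\hat a(\zeta-\zeta')|$, up to a constant. Since $e^{\ell(\zeta)}-1\le T^{-1}|\zeta|e^{\theta|\zeta|^{1/2}}$, Young's inequality gives
\[
\|ag\|_{\mathcal X_1}\le\big(\|a\|_{L^\infty}+C_\rho T^{-1}\big)\|g\|_{\mathcal X_1}.
\]
The same holds for $V$ and $V''$. Multiplications commute with the weight of $\mathcal X_2$.

Fourier multipliers commute with the weight of $\mathcal X_1$, and $\tilde D_z$ commutes with both weights. The multiplier $m((\eta-\eta_0)/T^2)$ is a convolution in $v$ whose kernel has modulus $CT^2|\check m(T^2v)|$. By the argument just given, its norm on $\mathcal X_2$ is at most $2\rho+C_\rho T^{-1}$. On the $k$th mode, $K$ is convolution with $(2\alpha p_0^2)^{-1}te^{-\alpha t|v|+iktv}$. Since $\ell(T^2v)\le\alpha t|v|/2$, the operators $K$, $BK$ and $B^2K=p_0^{-2}(\kappa^2K-1)$ are uniformly bounded on all three spaces.

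Now use \eqref{freeze}, and take $T$ large in terms of $\rho$. On the three spaces all $\tilde a_j$ are $O(1)$, while
\[
\tilde a_j-a_j^0\ \ (j=1,3,5),\qquad\tilde D_v-i\kappa,\qquad\tilde D_z,\qquad t^{-1}
\]
are $O(\rho)$. The constants do not depend on $\rho,\theta,\beta,T$. It follows that $\tilde{\mathcal E}K=-1+O(\rho)$. A Neumann series gives $\varphi=(-K+O(\rho))g$, and then
\[
\mathcal L(t)=-i\kappa\big(V+p_0^2V''K\big)+O(\rho).
\]
The symbol of $p_0^2K$ is $(\alpha^2+(k-\eta/t)^2)^{-1}$, so the first term is $\kappa A(-\eta/t)$.
\end{proof}

We now set
\begin{equation}\label{beta}
\beta=\frac{\theta\rho}{100(M+L)} .
\end{equation}
The family $\mathcal L(t)$ is bounded and strongly continuous. Let $g$ solve $\pa_tg=\mathcal L(t)g$ with
\begin{equation}\label{data}
g(T)=c_T\,e^{ik_0z+i\eta_0v}f_*(z)\,e^{-T^{3/2}(v-v_0)^2},\qquad\|g(T)\|_{L^2}=1 .
\end{equation}
We call a function \emph{negligible} if for each $n$ its $H^n$ norm is at most $e^{-\theta\rho T/10+o(T)}$, uniformly in $t$.

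\begin{lemma}\label{lem-loc}
The functions $(1-\chi_2)g$ and $(1-\chi_2)\varphi$ are negligible. So are the parts of $g$ and $\varphi$ with frequencies $|(k,\eta-\eta_0)|\ge\rho T^2$. Also $\|g(T)\|_{H^n}\le e^{o(T)}$ for each $n$.
\end{lemma}

\begin{proof}
The Gaussian in \eqref{data} has width $T^{-3/4}$ in $v$ and $T^{3/4}$ in $\eta$, and $|k|\lesssim T$. Hence both weighted norms of $g(T)$ are at most $e^{CT^{1/2}}$. By \eqref{Mb} and \eqref{beta}, both weighted norms of $g(t)$ and $\varphi(t)$ are at most
$\Lambda=e^{\theta\rho T/100+o(T)}$.

We have $(1+|k|+|\eta|)^n\le C_nT^{2n}e^{\ell(k,\eta-\eta_0)/2}$. This gives the bound on $g(T)$, and it bounds every $H^n$ norm of $g$ and $\varphi$ by $\Lambda e^{o(T)}$. Outside the frequency ball $\ell\ge\theta\rho T$, so the frequency tails gain a further factor $e^{-\theta\rho T/2}$.

On the support of $1-\chi_2$ the weight of $\mathcal X_2$ is at least $e^{\theta\rho T/4}$. Interpolating between $L^2$ and $H^{2n}$, the spatial tails are bounded in $H^n$ by $\Lambda e^{-\theta\rho T/8+o(T)}$. It remains to note that $\frac18-\frac1{100}>\frac1{10}$.
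\end{proof}

\subsection{Lower bound estimates}

\begin{lemma}\label{lem-grow}
If $\rho$ is small and $T$ is large, then $\|g(t)\|_{L^2}\ge ce^{\sigma\kappa(t-T)}$.
\end{lemma}

\begin{proof}
Let $\hat g(t,\eta)\in L^2(\T)$ be the Fourier transform in $v$. Let $g^\flat$ be the part of $g$ with $|\eta-\eta_0|\le\rho T^2$, and define
\[
\mathcal Q(t)=\int_{|\eta-\eta_0|\le\rho T^2}\big(Q(-\eta/t)\hat g(t,\eta),\hat g(t,\eta)\big)\,d\eta .
\]
In this range $\pa_t(-\eta/t)=\eta/t^2=\kappa+O(\rho)$. By \eqref{Q1}, \eqref{close} and the bounds on $Q,Q'$,
\[
\mathcal Q'\ge2\sigma\kappa\mathcal Q+\frac\kappa2\|g^\flat\|_{L^2}^2-C\rho\|g\|_{L^2}^2,
\]
with $C$ independent of $\rho$. By \eqref{Mb}, $\|g\|_{L^2}\ge e^{-M\beta T}\ge e^{-\theta\rho T/100}$. On the other hand $g-g^\flat$ is negligible. Thus $\|g^\flat\|_{L^2}^2\ge\frac12\|g\|_{L^2}^2$. We fix $\rho$ so that $C\rho\le\kappa/4$, and obtain $\mathcal Q'\ge2\sigma\kappa\mathcal Q$.

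At $t=T$ the packet \eqref{data} is concentrated at $-\eta/T=-k_0+O(T^{-1/4})$. Since $Q$ is Lipschitz, \eqref{Q2} shows that $\mathcal Q(T)$ tends to a positive limit as $T\to\infty$. The lemma follows from $\mathcal Q\le C\|g\|_{L^2}^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-window}]
We first check that $(\chi_1g,\chi_1\varphi)$ solves \eqref{sys} up to negligible errors. On the support of $\chi_1$ we have $\tilde a_j=a_j$. The symbols of $\tilde D_v-D_v$ and $\tilde D_z-D_z$ vanish for $|(k,\eta-\eta_0)|\le\rho T^2$ and grow polynomially. The commutators of $\chi_1$ with the differential operators in \eqref{sys} are supported where $\chi_2=0$. So the claim follows from Lemma \ref{lem-loc}.

Let $h$ and $\psi$ be the functions $\chi_1g$ and $t^{-2}\chi_1\varphi$ written in the variables $(x,y)$. This change of variables costs a power of $T$ in each $H^n$. Hence
\[
R_1=h-\Delta\psi,\qquad R_2=\pa_th+u\cdot\nabla h+\nabla^\perp\psi\cdot\nabla\omega
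\]
are negligible, and they are supported in a fixed bounded strip. Note that $\int h=\int R_1$ and $\frac d{dt}\int h=\int R_2$. We subtract from $h$ the product of $\int h$ and a fixed bump function of integral one. Then $R_1,R_2$ remain negligible, and $h,R_1,R_2$ have integral zero. By Poincar\'e's inequality on the strip, $R_j=\curl r_j$ with $r_j\in L^2_\sigma$ and $\|r_j\|_{L^2}\le C\|R_j\|_{L^2}$.

The field $w^a=\nabla^\perp\psi+r_1$ has vorticity $h$. It decays exponentially in $y$, and $\|w^a(T)\|_{H^n}\le e^{o(T)}$. Since
\[
\pa_th+u\cdot\nabla h+w^a\cdot\nabla\omega=\curl\big(r_2+\omega r_1^\perp\big),
\]
it solves \eqref{lin} with the force $r_2+\omega r_1^\perp$. Let $w$ be the exact solution with $w(T)=w^a(T)$. The energy estimate and \eqref{beta} give
\[
\|w(t)-w^a(t)\|_{L^2}\le e^{L\beta T-\theta\rho T/10+o(T)}\le1 .
\]

By Lemmas \ref{lem-loc} and \ref{lem-grow}, $\|h\|_{L^2}\approx\|g\|_{L^2}$ and $\|\nabla h\|_{L^2}\le T^C\|g\|_{L^2}$. Integration by parts gives $\|h\|_{L^2}^2\le\|w^a\|_{L^2}\|\nabla h\|_{L^2}$. Therefore
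\[
\|w^a((1+\beta)T)\|_{L^2}\ge cT^{-C}e^{\sigma\kappa\beta T}.
\]
The real or the imaginary part of $w$ has the required properties with $\lambda_1=\sigma\kappa\beta/2$.
\end{proof}

\section{Linear and nonlinear instability of scattering solutions}

\subsection{Upper bound estimates in Sobolev spaces}
We need a growth rate which does not depend on the number of derivatives. If $u+W$ solves \eqref{euler}, then
\begin{equation}\label{nonlin}
\pa_tW+u\cdot\nabla W+W\cdot\nabla u+W\cdot\nabla W+\nabla q'=0,\qquad\nabla\cdot W=0 .
\end{equation}
We let $W$ depend on a parameter $\tau\in\T$. In the next lemma norms are taken on $\Omega\times\T$ and include derivatives in $\tau$.

\begin{lemma}\label{lem-up}
Let $n\ge3$ and $c_0>0$, and let $I\subset[0,T]$ be an interval. Suppose that $W\in C(I;H^\infty)$ solves \eqref{lin}, or that it solves \eqref{nonlin} with $\|W\|_{W^{1,\infty}}\le e^{-c_0T}$. Then
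\[
\|W(t)\|_{H^n}\le e^{L|t-s|+o(T)}\|W(s)\|_{H^n},\qquad s,t\in I,
\]
where $o(T)$ depends only on $n,c_0$ and $u$.
\end{lemma}

\begin{proof}
Let $\mathcal Z=(T^{-2}\pa_x,T^{-5/2}\pa_y,T^{-2}\pa_\tau)$ and $\mathcal H=\sum_{|\mu|\le n}\|\mathcal Z^\mu W\|_{L^2}^2$. This is equivalent to $\|W\|_{H^n}^2$ up to a power of $T$. We apply $\mathcal Z^\mu$ to the equation and pair with $\mathcal Z^\mu W$. The pressure and the undifferentiated transport terms drop out. The terms $\mathcal Z^\mu W\cdot\nabla u$ contribute at most $2L\mathcal H$ to $|\mathcal H'|$.

The operator $(\mathcal Z^\nu u)\cdot\nabla$ is a combination of $\mathcal Z_1$ and $\mathcal Z_2$. For $|\nu|=1$ its coefficients are among
\[
\pa_xu^{(1)},\qquad T^{1/2}\pa_xu^{(2)},\qquad T^{-1/2}\pa_yu^{(1)},\qquad\pa_yu^{(2)} .
\]
For $|\nu|\ge2$ they are $O(T^{3/2-|\nu|})$ by \eqref{gradu}. Similarly $|\nabla\mathcal Z^\nu u|\lesssim T^{-|\nu|}$. By the Moser commutator estimate, the nonlinear term contributes at most $C_n\|W\|_{W^{1,\infty}}\|W\|_{H^n}^2\le T^{C_n}e^{-c_0T}\mathcal H$. Using \eqref{gradu} again, for large $T$ we get
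\[
|\mathcal H'|\le\Big(2L+C_n\big(\jt^{-1}+T^{1/2}\jt^{-2}+T^{-1/2}\big)\Big)\mathcal H .
\]
The integral of the inner bracket over $[0,T]$ is $O(T^{1/2})$.
\end{proof}

\subsection{Backward estimate}
The next lemma is a form of the conservation of the symplectic structure. It rests on the splitting of the Jacobi equation into \eqref{lin} and \eqref{jac}, for which see \cite{Pr}.

\begin{lemma}\label{lem-back}
Every solution of \eqref{lin} in $H^\infty_\sigma$ satisfies
\[
\|w(0)\|_{H^{-N}}\le C_N\jt^3\,\Gamma_N(t)\,\|w(t)\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $J_0\in H^\infty_\sigma$ and $\tilde w(t)=-S(t)\mathbb P(\omega(0)J_0^\perp)$. Let $J$ solve \eqref{jac} with source $\tilde w$ and $J(0)=J_0$. Then $J$ is divergence free, and
\begin{equation}\label{kelvin}
(\pa_t+u\cdot\nabla)\big(\curl\tilde w+J\cdot\nabla\omega\big)=0 .
\end{equation}
The transported quantity equals $\curl(\tilde w+\omega J^\perp)$ and vanishes initially. Thus $\tilde w=-\mathbb P(\omega J^\perp)$ for all times. From \eqref{lin} and \eqref{jac},
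\[
\frac d{dt}(w,J)=-(w\cdot\nabla u,J)+(w,J\cdot\nabla u)+(w,\tilde w)=(w,\omega J^\perp+\tilde w)=0 .
\]
The homogeneous part of \eqref{jac} is solved by pushing forward with the flow. So Lemma \ref{lem-base}(c) and Duhamel's formula give
\[
\|J(t)\|_{L^2}\le C\jt^2\Big(\|J_0\|_{L^2}+\int_0^t\|\tilde w\|_{L^2}ds\Big)\le C_N\jt^3\Gamma_N(t)\|J_0\|_{H^N}.
\]
We insert this in $(w(0),J_0)=(w(t),J(t))$ and take $J_0=(1-\Delta)^{-N}w(0)$.
\end{proof}

\subsection{Lower bound estimates from the initial time}

\begin{proof}[Proof of Theorem \ref{thm-scat}]
(1) Let $w$ be given by Proposition \ref{prop-window}, and write $\Gamma=1+\Gamma_N((1+\beta)T)$. By Lemmas \ref{lem-back} and \ref{lem-up},
\[
\|w(0)\|_{H^{-N}}\le e^{o(T)}\Gamma,\qquad\|w(0)\|_{H^n}\le e^{LT+o(T)} .
\]
For $n>N+3$, interpolation with $\vartheta=2N/(n+N)$ yields
\[
e^{\lambda_1T}\le\Gamma\|w(0)\|_{H^N}\le\Gamma\|w(0)\|_{H^{-N}}^{1-\vartheta}\|w(0)\|_{H^n}^\vartheta\le\Gamma^2e^{\vartheta LT+o(T)} .
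\]
Letting $T\to\infty$ and then $n\to\infty$, we obtain
\[
\liminf_{T\to\infty}\frac{\log\Gamma_N(T)}T\ge\frac{\lambda_1}{2(1+\beta)} .
\]
Thus (1) holds with $\lambda=\lambda_1/4$, which is independent of $N$.

(2) Let $0<\lambda'<\lambda$. By (1), the family $e^{-\lambda't}S(t)$ is not equicontinuous from the Fr\'echet space $H^\infty_\sigma$ to $L^2$. By the Banach--Steinhaus theorem it is unbounded at each point of a residual set. Taking a sequence $\lambda'\uparrow\lambda$ gives the claim for $w$. Next, \eqref{kelvin} also holds for the pair $(w,J)$ with $J(0)=0$. It gives
\[
w(t)+\mathbb P(\omega J^\perp)(t)=\mathbb P\big[(DX_t^{-1})^{\top}\,w(0)\circ X_t^{-1}\big].
\]
Hence $\|w(t)\|_{L^2}\le C\|J(t)\|_{L^2}+C\jt\|w(0)\|_{L^2}$, which gives the claim for $J$.

(3) We follow a smooth curve of initial data, in the spirit of Yomdin's bound on local volume growth \cite{Yo}. Let $T=\frac2\lambda\log\delta^{-1}$ and $c_0=\gamma\lambda/8$, so that $\delta^\gamma=e^{-4c_0T}$. Fix $n\ge\max(N,6)$ with $3(L+1)/n\le c_0/2$. By (1), for small $\delta$ there are $t_*\le T$ and $w_*\in H^\infty_\sigma$ with
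\[
\|w_*\|_{H^n}=1,\qquad\|S(t_*)w_*\|_{L^2}\ge\tfrac12\delta^{-2}.
\]
Let $W$ solve \eqref{nonlin} with $W(0)=\delta\sin\tau\,w_*$. Suppose that (3) fails. Then $\|W(t,\cdot,\tau)\|_{L^2(\Omega)}\le\delta^\gamma$ for all $t\le T$ and all $\tau$.

The bound $\|W\|_{W^{1,\infty}(\Omega\times\T)}\le e^{-c_0T}$ holds strictly at $t=0$. As long as it persists, Lemma \ref{lem-up} gives $\|W\|_{H^n}\le e^{(L+1)T}$. Therefore
\[
\|W\|_{W^{1,\infty}}\le C\|W\|_{H^3}\le C\|W\|_{L^2}^{1-3/n}\|W\|_{H^n}^{3/n}\le Ce^{-3c_0T/2}.
\]
By continuity these bounds hold on all of $[0,T]$. At $\tau=0$ we have $W=0$ and $\pa_\tau W=\delta S(t)w_*$. The trace inequality now gives
\[
\tfrac12\delta^{-1}\le\|\pa_\tau W(t_*,\cdot,0)\|_{L^2(\Omega)}\le C\|W(t_*)\|_{H^3}\le1,
\]
which is false for small $\delta$.
\end{proof}

\section{The dichotomy near the Couette flow}
Let $f_{in}\in\mathcal B_\epsilon$. In Theorem \ref{thm-BM} we have $b'=1-P_0f_\infty$, so $b'\in\G$ and $\|b'-1\|_{W^{2,\infty}}\lesssim\epsilon$. The function $\Theta=\int_0^t(P_0u^{(1)}-b)ds$ is bounded in $\G$ and converges as $t\to\infty$, and
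\[
F(t,z,b(y))=-1+f\big(t,z-\Theta(t,y),y\big).
\]
Hence $u$ scatters to $b$. Moreover $\pa_zF_\infty\equiv0$ if and only if $\pa_xf_\infty\equiv0$.

\begin{proposition}\label{prop-rigid}
Let $\epsilon$ be small and $f_{in}\in\mathcal B_\epsilon$. If $\pa_zF_\infty\equiv0$, then $u\equiv(b,0)$.
\end{proposition}

We use the following linear stability result of Zillinger \cite{Zi}. We include its short proof by a ghost weight \cite{Al}; the same weight is used in \cite[Section 4.1]{LMZ}.

\begin{lemma}\label{lem-shear}
If $\|b'-1\|_{W^{2,\infty}}$ is small, then the solution operators of \eqref{lin} at $u=(b,0)$ are bounded on $H^1_\sigma$, uniformly in $t\in\R$.
\end{lemma}

\begin{proof}
The mode $k=0$ of $w$ is constant in time. For $k\neq0$ it suffices to bound the vorticity in $L^2$. In the variables $(z,v)$, the $k$th modes of the vorticity and stream function satisfy
\[
\pa_tg_k=ik\,(b''\circ b^{-1})\phi_k,\qquad\big(p(\pa_v-ikt)\big)^2\phi_k-k^2\phi_k=g_k .
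\]
Let $\mathcal N$ be the multiplier $(k^2+(\eta-kt)^2)^{1/2}$. Then $\|\mathcal N(a\phi_k)\|_{L^2}\le C\|a\|_{W^{1,\infty}}\|\mathcal N\phi_k\|_{L^2}$. Testing the second equation with $\phi_k/p$ gives $\|\mathcal N\phi_k\|_{L^2}\le C\|\mathcal N^{-1}g_k\|_{L^2}$. Therefore
\[
\frac d{dt}\int e^{\arctan(\eta/k-t)}|\hat g_k|^2d\eta\le\big(-ck^2+C|k|\,\|b''\|_{W^{1,\infty}}\big)\|\mathcal N^{-1}g_k\|_{L^2}^2\le0 .
\]
Negative times follow on replacing $(t,k)$ by $(-t,-k)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-rigid}]
We have $F_\infty=P_0F_\infty=-p$ and $\|F_{\neq}\|_{C^n}\le2\|F-F_\infty\|_{C^n}$. Integrating \eqref{dtF} gives
\[
\|F(t)-F_\infty\|_{C^n}\le C_n\int_t^\infty\langle s\rangle^{-2}\|F(s)-F_\infty\|_{C^{n+5}}\,ds .
\]
By iteration, $F-F_\infty$ decays faster than any power of $t$ in each $C^n$.

Let $W=u-(b,0)$ and $h=\curl W=\omega+b'$. In the profile variables $h$ is $F-F_\infty$, so $\|h(t)\|_{W^{1,\infty}}\lesssim\jt^{-2}$. Theorem \ref{thm-BM} and $\pa_xf_\infty\equiv0$ give $\|W(t)\|_{H^1}\to0$. The field $W$ solves the equation linearized at $(b,0)$ with the force $-\mathbb P(hW^\perp)$. By Lemma \ref{lem-shear}, for $0\le t\le t'$,
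\[
\|W(t)\|_{H^1}\le C\|W(t')\|_{H^1}+C\int_t^{t'}\langle s\rangle^{-2}\|W(s)\|_{H^1}ds .
\]
Gronwall's inequality gives $\|W(0)\|_{H^1}\le C\|W(t')\|_{H^1}$ with $C$ independent of $t'$. Hence $W(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The bound on $DX_t$ is Lemma \ref{lem-base}(c). If $f_{in}$ is independent of $x$, then $u$ is a steady shear flow and Lemma \ref{lem-shear} applies. Otherwise $\pa_zF_\infty\not\equiv0$ by Proposition \ref{prop-rigid}, and Theorem \ref{thm-scat} applies.
\end{proof}

\appendix
\section{Estimates for the background flow}\label{app-A}

\begin{proof}[Proof of Lemma \ref{lem-base}]
Let $Y=b^{-1}$, so that $Y'=1/p$. For $k\ne0$ the Biot--Savart law reads
\begin{gather*}
\Psi_k(t,v)=-\frac1{2|k|}\sum_\pm\int_0^\infty e^{\mp iktr}H_k^\pm(t,v,r)\,dr,\\
H_k^\pm=e^{-|k||Y(v\pm r)-Y(v)|}\,(Y'F_k)(t,v\pm r).
\end{gather*}
Write $|Y(v\pm r)-Y(v)|=r\,m(v,r)$. The functions $m(\cdot,r)$ are bounded in $\G$, and $m\ge m_0>0$. By Cauchy's inequalities, $|\pa_m^ne^{-|k|rm}|\le n!(2/m_0)^ne^{-|k|rm_0/2}$. A derivative in $r$ of the exponential only produces the factor $-|k|Y'(v\pm r)$. Also $e^{c|k|^{1/2}}F_k$ is bounded in $\G(\R)$ for some $c>0$. Composition and multiplication therefore give
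\[
|\pa_v^n\pa_r^jH_k^\pm|\le CR^n(n!)^2e^{-c|k|^{1/2}-cr},\qquad j\le3 .
\]
In particular $\Psi_{\neq}$ is bounded in $\G$.

For $t\ge1$ we integrate by parts three times in $r$. The boundary terms of order $t^{-1}$ cancel, because $H_k^+=H_k^-$ at $r=0$. At the same point $\pa_rH_k^++\pa_rH_k^-=-2|k|(Y')^2F_k$. Hence
\[
\Psi_k=-\frac{F_k}{p^2k^2t^2}+t^{-3}\mathcal R_k,\qquad|\pa_v^n\mathcal R_k|\le CR^n(n!)^2e^{-c|k|^{1/2}} .
\]
Summing in $k$ proves the statements on $\Psi_{\neq}$ in (a). With only two integrations by parts we get $\|\Psi_k\|_{C^n}\le C_n\jt^{-2}|k|^{-1}\|F_k\|_{C^{n+2}}$, and so
\begin{equation}\label{fin}
\|\Psi_{\neq}\|_{C^n}\le C_n\jt^{-2}\|F_{\neq}\|_{C^{n+4}} .
\end{equation}

Averaging \eqref{euler} gives $\pa_tP_0u^{(1)}=P_0(u^{(2)}\omega)=P_0(F\pa_z\Psi)$. Since $P_0(F\,\pa_z^{-1}F_{\neq})=0$, the right side is $O(\jt^{-3})$ in $\G$. This cancellation was observed in \cite{BM}. Integrating from $t$ to $\infty$, we find that $-p\,\pa_vP_0\Psi=P_0u^{(1)}-b$ is $O(\jt^{-2})$ in $\G$. This completes (a).

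By \eqref{prof}, $\pa_tF=-p\{\Psi_{\neq},F\}+p\,(\pa_vP_0\Psi)\,\pa_zF_{\neq}$. Together with (a) and \eqref{fin}, this gives (b).

The bounds \eqref{gradu} follow by differentiating the formula for $u$ in \eqref{prof}. In the variables $(z,v)$ particles move with velocity $p(-\pa_v\Psi,\pa_z\Psi)$, which is $O(\jt^{-2})$ in $C^1$. Their flow is thus bi-Lipschitz uniformly in time. Returning to $(x,y)$ costs a factor $\jt$, which proves (c).
\end{proof}

\section{Rayleigh equation}\label{app-B}

\begin{proof}[Proof of Lemma \ref{lem-ray}]
Let $U=V(z)-z-\fc$ with $\operatorname{Im}\fc>0$.

\emph{The long wave dispersion function.} Summing over periods gives
\[
I(\fc):=\int_\R\frac{dz}{U^2}=\int_0^{2\pi}\frac{dz}{4\sin^2(U/2)}=-\sum_{l\ge1}l\,e^{il\fc}\int_0^{2\pi}e^{il(z-V(z))}dz .
\]
Suppose that all the coefficients vanish. Then $z\mapsto z-V(z)$ preserves Lebesgue measure on $\T$. The image of each arc is then at least as long as the arc, so $|1-V'|\ge1$ everywhere. Since $1-V'$ is continuous with mean one, this forces $V'\equiv0$, which is excluded. Hence
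\[
I(\fc)=\iota\,e^{il\fc}\big(1+O(e^{-\operatorname{Im}\fc})\big)\qquad\text{as }\operatorname{Im}\fc\to\infty,
\]
for some $l\ge1$ and $\iota\ne0$.

Choose $\fc_\alpha$ with $\iota e^{il\fc_\alpha}=2\alpha$ and $|\operatorname{Re}\fc_\alpha|\le\pi$. We work in the disc $|\fc-\fc_\alpha|\le1/l$, and $o(1)$ refers to $\alpha\to0$, uniformly in this disc. There $\operatorname{Im}\fc\to\infty$, $\alpha|\fc|\to0$, and $|U|\approx|z|+\operatorname{Im}\fc$.

\emph{The decaying solution on $z\ge0$.} If $\phi_1'=U^{-2}\phi_2$ and $\phi_2'=\alpha^2U^2\phi_1$, then $\phi=U\phi_1$ solves \eqref{ray}. The ratio $r=\phi_1/\phi_2$ must satisfy
\begin{equation}\label{ric}
r'=U^{-2}-\alpha^2(Ur)^2 .
\end{equation}
With $Z=\alpha z$, we look for a solution
\[
r_+(z)=-\int_z^\infty\frac{dz'}{U^2}+\alpha\Big(\frac1{1+Z}+\frac{\xi(Z)}{(1+Z)^2}\Big).
\]
The function $j=-U\int_z^\infty U^{-2}$ equals $1+O((z+\operatorname{Im}\fc)^{-1})$. So both $(1+Z)(j-1)$ and $a=\alpha(V-\fc)$ are $o(1)$, uniformly in $z\ge0$. Since $\alpha U=a-Z$, we have
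\begin{equation}\label{Ur}
(1+Z)Ur_+=1+\varrho-\frac{Z\xi}{1+Z},\qquad
\varrho=(1+Z)(j-1)+a\Big(1+\frac\xi{1+Z}\Big).
\end{equation}
Equation \eqref{ric} becomes $\pa_Z\xi=2\xi-2\varrho-\big(\varrho-\frac{Z\xi}{1+Z}\big)^2$. We solve it in the form
\[
\xi(Z)=\int_Z^\infty e^{-2(Z'-Z)}\Big[2\varrho+\Big(\varrho-\frac{Z'\xi}{1+Z'}\Big)^2\Big]dZ' .
\]
For small $\alpha$ the right side is a contraction on a small ball of $C_b([0,\infty))$. Its fixed point is $o(1)$ and depends holomorphically on $\fc$.

Set $\phi_2=\exp\int_0^z\alpha^2U^2r_+$ and $\phi_1=r_+\phi_2$. By \eqref{Ur},
\[
\alpha^2U^2r_+=\alpha\,\frac{a-Z}{1+Z}\,(1+o(1)).
\]
Its real part is at most $-\alpha/4$ for $Z\ge1$. Therefore $\phi=Ur_+\phi_2$ decays exponentially as $z\to+\infty$, and
\[
r_+(0)=-\int_0^\infty U^{-2}dz+\alpha(1+o(1)).
\]

\emph{Matching.} The reflection $z\mapsto-z$ replaces $(V,\fc,r)$ by $(-V(-\cdot),-\fc,-r(-\cdot))$. The construction of $r_+$ used only the size of $\operatorname{Im}\fc$, and not its sign. It therefore gives a solution on $z\le0$ which decays exponentially, with $\phi_2(0)=1$ and
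\[
r_-(0)=\int_{-\infty}^0U^{-2}dz-\alpha(1+o(1)).
\]
The two solutions join smoothly if $r_-(0)=r_+(0)$. The difference is holomorphic in $\fc$, and
\[
\frac{r_-(0)-r_+(0)}{2\alpha}=e^{il(\fc-\fc_\alpha)}-1+o(1).
\]
By Rouch\'e's theorem it has a zero in the disc for every small $\alpha$.
\end{proof}

\end{document}
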